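\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,tcolorbox,hyperref}
\tcbset{colframe=black,colback=white,boxrule=0.5pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Sh}{\widehat{S}}
\DeclareMathOperator{\ncrank}{ncrank}
\DeclareMathOperator{\nnz}{nnz}

\title{Non-Commutative Rank and Shrunk Subspaces\\ in Subquartic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-commutative rank of a space of $n\times n$ matrices can be computed in polynomial time, but no bound below $n^4$ appears to be known. The standard randomized algorithm takes the rank of an $n^2\times n^2$ blow-up and uses $n^{2\omega}$ operations. We give a Las Vegas algorithm that computes the non-commutative rank of $m$ given matrices over any field, together with an optimal shrunk subspace, in $\Ot((m+n)n^\omega)$ field operations. For $m=O(n)$ this is $O(n^{3.372})$. The method also approximates the rank within $\varepsilon n$ at a cost linear in $1/\varepsilon$, and it decides finiteness of a Brascamp--Lieb constant whose exponents have denominator $q$ in $\Ot(qn^{\omega+1})$ operations.

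We start from the $k$-fold union matrix behind the sensitivity oracles of Choudhary, Kumar and Saggi, and put subspaces in place of vectors. The rank of this matrix then ceases to obey the matroid union formula. A sensitivity argument shows that it is off by at most the effect of $O(\log n)$ additional copies.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A_1,\dots,A_m$ be $n\times n$ matrices over a field $\F$, and let $\A$ be their linear span. The \emph{non-commutative rank} $\ncrank(\A)$ is the rank of $\sum_i x_iA_i$ when the variables $x_i$ do not commute, that is, its rank over the free skew field~\cite{Coh95}. Fortin and Reutenauer~\cite{FR04} proved the following analogue of Hall's theorem:
\begin{equation}\label{eq:FR}
n-\ncrank(\A)\;=\;\max_{U\subseteq\F^n}\bigl(\dim U-\dim\A U\bigr),
\qquad\text{where }\ \A U:=\textstyle\sum_i A_iU .
\end{equation}
A maximizer $U$ is called an \emph{optimal shrunk subspace}. Bipartite matching, linear matroid intersection, fractional matroid parity, rational identity testing and feasibility of Brascamp--Lieb inequalities all reduce to this problem~\cite{Lov89,OS23,GGOW16,GGOW18}.

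Several polynomial-time algorithms have been found in the last decade. All of them are far slower than computing the rank of one matrix.
\begin{itemize}
\item Derksen and Makam~\cite{DM17} showed that $\sum_iA_i\otimes X_i$ has rank $d\cdot\ncrank(\A)$ for generic $d\times d$ matrices $X_i$ once $d\ge n-1$. This \emph{blow-up} has about $n^4$ entries, and its rank costs $n^{2\omega}$ operations.
\item Operator scaling~\cite{Gur04,GGOW16,FSG23} works in characteristic zero. Its analysis allows for at least $n^2$ iterations, each of which inverts an $n\times n$ matrix.
\item The deterministic algorithms for arbitrary fields~\cite{IQS17,IQS18,HH21} have polynomial running times of considerably higher degree.
\end{itemize}
None of these bounds would drop below $n^4$ even if $\omega$ were $2$ and $m$ were constant. This leaves the following question.

\begin{tcolorbox}
\emph{Can the non-commutative rank, and a shrunk subspace that certifies it, be computed in truly subquartic time?}
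\end{tcolorbox}

We show that they can. Our starting point is the work of Choudhary, Kumar and Saggi~\cite{CKS26} on sensitivity oracles for matroid packing and covering. They encode a $k$-fold matroid union as a stack of randomly scaled copies of one matrix, following~\cite{NSV94}. Every element has its own random variables, so an update to a few elements leaves the rest of the stack untouched and can be repaired locally. They use this locality to answer queries. We use it to prove a rank formula for a stack in which the elements are subspaces.

\subsection{Our Contributions}

Table~\ref{tab:main} lists the results. Here $\nnz$ is the total number of non-zero entries of $A_1,\dots,A_m$. We have $\omega<2.372$ over every field~\cite{ADV25}, and a recent preprint gives $\omega\le9/4$ over the complex numbers~\cite{Ope26}.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}llll@{}}
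\toprule
\textbf{Problem} & \textbf{Via the blow-up} & \textbf{This paper} & \textbf{Ref.}\\
\midrule
$\ncrank(\A)$ & $n^{2\omega}$ & $\Ot((m+n)n^\omega)$ & Thm~\ref{thm:ncrank}\\
$\max_U(\alpha\dim U-\beta\dim\A U)$ & $((\alpha+\beta)n)^{2\omega}$ & $\Ot((\alpha+\beta)(m+n)n^\omega)$ & Thm~\ref{thm:ncrank}\\
$\ncrank(\A)$ up to $\varepsilon n$ & -- & $\Ot((\nnz+n^\omega)/\varepsilon)$ & Cor~\ref{cor:approx}\\
Brascamp--Lieb finiteness & $(qn)^{2\omega}$ & $\Ot(qn^{\omega+1})$ & Thm~\ref{thm:BL}\\
\bottomrule
\end{tabular}
\caption{Numbers of field operations. The second column omits the cost of forming the blow-up.}
\label{tab:main}
\end{table}

\paragraph{Non-commutative rank.}
Our algorithm is Las Vegas and returns an optimal shrunk subspace. For $m=O(n)$ it takes $\Ot(n^{\omega+1})$ operations. A Monte Carlo version takes $\Ot(n\cdot\nnz+n^{\omega+1})$ operations for any $m$. The proof also shows that a blow-up built from $O(n\log n)$ random members of $\A$ determines the non-commutative rank, whereas the usual blow-up consists of about $n^2$ of them (Remark~\ref{rem:loewner}).

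\paragraph{A union theorem for subspaces.}
All entries of the table follow from one statement, Theorem~\ref{thm:union}. It compares the nullity of a structured random matrix with the maximum of a supermodular function on the lattice of subspaces, and it reads the smallest maximizer off the kernel.

\paragraph{Scope.}
The algorithms are randomized, and we count field operations rather than bit operations. We do not reach $\Ot(n^\omega)$, and we do not know whether that bound is attainable.

\subsection{Technical Overview}

\paragraph{Unions as interpolation.}
Take row vectors $a_1,\dots,a_N\in\F^w$, and let $\M$ be the matrix whose $t$-th row is $(a_t,\,z_ta_t,\,\dots,\,z_t^{k-1}a_t)$. This is the transposed $k$-fold union matrix of~\cite{NSV94,CKS26}, with powers of a single variable $z_t$ as the scalings of element $t$. A kernel vector of $\M$ is a vector polynomial $\sigma(z)$ of degree less than $k$ with $a_t\,\sigma(z_t)=0$ for all $t$. The matroid union theorem says that the nullity of $\M$ is
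\[
\max_{S\subseteq\F^w}\bigl(k\dim S-|\{t:a_tS\ne0\}|\bigr).
\]
Since the kernel solves an interpolation problem, it can be computed at a cost that is nearly linear in the number of rows.

\paragraph{From vectors to subspaces.}
To express non-commutative rank, let $w=2n$ and $N=2k$. Replace $a_t$ by the matrix $(-B_t\mid I)$, where $B_t$ is a generic member of $\A$. The kernel now consists of the pairs of vector polynomials $(f,g)$ of degree less than $k$ with
\[
g(z_t)=B_t\,f(z_t)\qquad(1\le t\le 2k).
\]
Let $c=n-\ncrank(\A)$. Counting solutions inside $U\oplus\A U$, for an optimal shrunk subspace $U$, shows that the nullity is at least $kc$. Equality can fail. For the $3\times3$ skew-symmetric matrices and $k=1$, the nullity is $1$ while $c=0$. We prove that the nullity is at most $kc+O(n\log n)$, \emph{for every $k$}. So $k=\Theta(n\log n)$ determines $c$.

\paragraph{Sensitivity as a proof technique.}
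Let $\Sh$ be the span of the values $\sigma(0)$, over all kernel vectors and all choices of the random parameters. It is the natural candidate for the maximizer. The difficulty is that one choice of the parameters might see only a small part of $\Sh$. Two facts remove this difficulty.
\begin{enumerate}
\item \emph{Few updates suffice.} Starting from generic parameters, all of $\Sh$ is spanned by systems that differ from the given one in at most $\log_2w$ elements (Lemma~\ref{lem:conc}).
\item \emph{Updates are cheap to repair.} Suppose $\sigma$ solves a system that differs from the given one on a set $T$ of elements. Then $\sigma\cdot\prod_{t\in T}(z-z_t)$ solves the given system. So $|T|$ updates cost $|T|$ more copies, however large $k$ is.
\end{enumerate}
Hence with $\log_2w$ more copies, the solutions of one system span $\Sh$. This forces the constraints restricted to $\Sh$ to be independent, and the nullity bound follows by counting.

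\subsection{Related Works}

\noindent\emph{Special Matrix Spaces.}
When the $A_i$ have rank one, the commutative and non-commutative ranks agree~\cite{Lov89}, and a single random matrix suffices; see also~\cite{Har09}. When they are skew-symmetric of rank two, a blow-up of order two suffices~\cite{OS23}. In general the order must grow polynomially with $n$~\cite{DM17}.

\medskip\noindent\emph{Structured Blow-Ups.}
Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT26} use the polynomial method, in a form inspired by subspace designs, to obtain deterministic parallel algorithms for bipartite matching and non-commutative rank. Their constructions also interpret kernel vectors as polynomials, and they are the closest in spirit to ours. Their goals are determinism and small depth, and we know of no subquartic sequential bound derived from them.

\medskip\noindent\emph{Rank Concentration.}
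Lemma~\ref{lem:conc} is a version, for blocks of variables, of a known principle from polynomial identity testing. It goes back to the rank concentration of Agrawal, Saha and Saxena~\cite{ASS13} and the cone-closed bases of Forbes, Ghosh and Saxena~\cite{FGS18}. We include a proof of the form we need.

\medskip\noindent\emph{Interpolation.}
The connection between rational interpolation and Loewner matrices is classical~\cite{AA86}, and we use the fast interpolation bases of~\cite{JNSV17} as a black box. In geometric terms, Theorem~\ref{thm:union} says that a generic modification of a trivial bundle on the projective line is nearly as balanced as its constant subbundles allow. Landesman and Litt~\cite{LL24} prove statements of a similar kind for isomonodromic deformations; we do not use them.

\medskip\noindent\emph{Sensitivity Oracles.}
The algebraic treatment of a few updates in~\cite{CKS26} builds on van den Brand and Saranurak~\cite{BS19}. Neither paper considers non-commutative rank.

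\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states the tools we import. Section~\ref{sec:union} proves the union theorem for subspaces, and Section~\ref{sec:alg} turns it into an algorithm. Section~\ref{sec:apps} contains the applications.

\section{Preliminaries}\label{sec:prelim}

The notation $\Ot(\cdot)$ hides factors polylogarithmic in the dimensions and the integer weights. If $S$ is a subspace of $\F^w$ and $\K$ is an extension of $\F$, we write $S_\K$ for the $\K$-span of $S$. We use the next fact repeatedly. It follows by applying the linear forms that vanish on $W$.

\begin{observation}\label{obs:coeff}
Let $W$ be a subspace of $\K^w$ and let $y$ be a tuple of indeterminates. A vector $v\in\K[y]^w$ lies in $W_{\K(y)}$ if and only if all its coefficient vectors lie in $W$.
\end{observation}

\paragraph{Algebraic Primitives.}
Besides~\eqref{eq:FR}, we import two results.

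\begin{lemma}[Schwartz--Zippel]\label{lem:SZ}
A non-zero polynomial of degree $d$ vanishes with probability at most $d/|\Omega|$ when its variables are drawn independently and uniformly from a finite set $\Omega\subseteq\F$.
\end{lemma}

\begin{lemma}[Interpolation bases, \cite{JNSV17}]\label{lem:interp}
Let $c_1,\dots,c_R\in\F^{1\times w}$ and $e_1,\dots,e_R\in\F$ be given. The module
\[
\{\sigma\in\F[z]^w:\ c_j\,\sigma(e_j)=0\text{ for all }j\}
\]
is free of rank $w$. A \emph{reduced} basis $b_1,\dots,b_w$ of it can be computed deterministically in $\Ot(w^{\omega-1}(R+w))$ operations. Reduced means that $\deg\sum_ju_jb_j=\max_j(\deg u_j+\deg b_j)$ for all $u_1,\dots,u_w\in\F[z]$.
\end{lemma}

This is the case of a diagonal multiplication matrix and the uniform shift in~\cite{JNSV17}.

\paragraph{Subspace Systems.}
All our problems are instances of the following one.

\begin{definition}
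A \emph{subspace system} consists of matrices $C_1,\dots,C_\ell$ and positive integers $p_1,\dots,p_\ell,q$. The matrix $C_i$ has $r_i\ge1$ rows and $w\ge2$ columns. Its entries are polynomials over $\F$, of degree at most one, in a tuple $\xi$ of indeterminates. For a subspace $S\subseteq\F^w$ put
\[
\rho_i(S):=\dim C_i\bigl(S_{\F(\xi)}\bigr),
\qquad
\delta(S):=q\dim S-\sum_{i=1}^{\ell}p_i\,\rho_i(S),
\qquad
\delta^*:=\max_S\delta(S).
\]
\end{definition}

\begin{lemma}\label{lem:super}
For all subspaces $S,S'$ we have $\delta(S)+\delta(S')\le\delta(S\cap S')+\delta(S+S')$. Consequently there is a maximizer $S^*$ of $\delta$ that is contained in every maximizer.
\end{lemma}

\begin{proof}
Dimension is modular. Each $\rho_i$ is submodular, because the image of $S+S'$ is the sum of the two images, while the image of $S\cap S'$ lies in their intersection. This gives the inequality. It implies that the intersection of two maximizers is a maximizer, so a maximizer of least dimension is contained in all the others.
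\end{proof}

Throughout, $L:=\lfloor\log_2w\rfloor$.

\section{A Union Theorem for Subspaces}\label{sec:union}

\subsection{The Union Matrix}

Fix a subspace system and an integer \emph{scale} $s\ge1$. Put
\[
k:=sq,\qquad N:=s\sum_ip_i .
\]
In this section we assume $|\F|\ge k$.

Make $sp_i$ copies of each $C_i$, and call the resulting $N$ matrices $C^{(1)},\dots,C^{(N)}$. The copy $C^{(t)}$ receives its own tuple $\xi^{(t)}$ of indeterminates, and one further indeterminate $z_t$. Write $x_t=(z_t,\xi^{(t)})$ and $x=(x_1,\dots,x_N)$, and let $\K:=\F(x)$.

\begin{definition}[Union matrix]
For $D\ge0$, let $\M_D$ be the block matrix over $\K$ whose $t$-th block row is
\[
\bigl(C^{(t)},\ z_tC^{(t)},\ \dots,\ z_t^{D-1}C^{(t)}\bigr).
\]
We identify its kernel with
\[
H_D:=\{\sigma\in\K[z]^w:\ \deg\sigma<D,\ \ C^{(t)}\sigma(z_t)=0\text{ for all }t\}.
\]
\end{definition}

For a subspace $S\subseteq\F^w$, let $H_D(S)$ consist of those $\sigma\in H_D$ whose coefficients lie in $S_\K$. Define
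\[
h_D(S):=\dim_\K H_D(S),\qquad E_D(S):=\{\sigma(0):\sigma\in H_D(S)\}.
\]
We omit $S$ when $S=\F^w$. The number of unknowns minus the number of constraints is
\begin{equation}\label{eq:chi}
\chi_D(S):=D\dim S-s\sum_ip_i\rho_i(S)\;=\;s\,\delta(S)+(D-k)\dim S .
\end{equation}

\begin{lemma}\label{lem:count}
For every subspace $S\subseteq\F^w$ and every $D\ge1$:
\begin{enumerate}
\item[(i)] $h_D(S)\ge\chi_D(S)$, with equality if $D\ge N$;
\item[(ii)] $\dim E_D(S)=h_D(S)-h_{D-1}(S)$;
\item[(iii)] if $E_D(S)=S_\K$, then $h_D(S)=\chi_D(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The space $H_D(S)$ is the kernel of the map $\sigma\mapsto(C^{(t)}\sigma(z_t))_t$. Its domain has dimension $D\dim S$. Its codomain $\bigoplus_tC^{(t)}(S_\K)$ has dimension $s\sum_ip_i\rho_i(S)$. For $D\ge N$ the map is onto, since values at $N$ distinct points can be prescribed freely.

(ii) Every $z_t$ is non-zero. So the members of $H_D(S)$ that vanish at $0$ are exactly the polynomials $z\sigma$ with $\sigma\in H_{D-1}(S)$.

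(iii) For $D'>D$ we have $H_{D'}(S)\supseteq H_D(S)$, and therefore $E_{D'}(S)=S_\K$. By (ii), $h_{D'}(S)$ exceeds $h_{D'-1}(S)$ by $\dim S$, and the same is true of $\chi$. The two functions agree for large $D'$ by (i), so they agree at $D$.
\end{proof}

\subsection{Logarithmically Many Updates Suffice}

Let $\varphi_1,\dots,\varphi_b\in\F[x]^w$, and let $T\subseteq[N]$. Expand each $\varphi_j$ as a polynomial in the blocks $x_t$ with $t\in T$. The coefficients are vectors of polynomials in the remaining blocks. We call them the \emph{$T$-coefficients} of $\varphi_j$, and we let $P_T\subseteq\K^w$ be the $\K$-span of the $T$-coefficients of all the $\varphi_j$. Informally, $P_T$ is what the $\varphi_j$ span when the elements of $T$ may be updated arbitrarily.

\begin{lemma}\label{lem:conc}
$P_{[N]}=\sum_{|T|\le L}P_T$.
\end{lemma}

\begin{proof}
Clearly $P_T\subseteq P_{[N]}$ for every $T$. Order the subsets of $[N]$ by the value $\sum_{t\in T}2^t$. Call $T$ \emph{new} if $P_T\not\subseteq\sum_{T'<T}P_{T'}$. The spaces $P_T$ with $T$ new span $P_{[N]}$. Each of them increases the dimension of the running sum, so there are at most $w$ new sets.

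We claim that if $T$ is not new and $i\notin T$, then $T\cup\{i\}$ is not new. Put
\[
W:=\sum_{T''<T\cup\{i\}}P_{T''}.
\]
If $T'<T$, then $T'\cup\{i\}<T\cup\{i\}$, whether or not $i\in T'$. Hence $P_{T'\cup\{i\}}\subseteq W$.

Let $v$ be a $T$-coefficient of some $\varphi_j$. Since $T$ is not new, $v=\sum_a\lambda_av_a$, where $\lambda_a\in\K$ and each $v_a$ is a $T_a$-coefficient for some $T_a<T$. Let $y$ be a fresh copy of the block $x_i$. Let $\iota:\K\to\K(y)$ be the field embedding that sends $x_i$ to $y$ and fixes $\F$ and the other blocks.

Each $\iota(v_a)$ is a polynomial in $y$ whose coefficients lie in $P_{T_a\cup\{i\}}\subseteq W$. (If $i\in T_a$, this polynomial is the constant $v_a$.) Therefore
\[
\iota(v)=\sum_a\iota(\lambda_a)\,\iota(v_a)\in W_{\K(y)} .
\]
By Observation~\ref{obs:coeff}, the coefficients of $\iota(v)$ with respect to $y$ lie in $W$. These are the coefficients of $v$ with respect to $x_i$. As $v$ varies they include all the $(T\cup\{i\})$-coefficients. So $P_{T\cup\{i\}}\subseteq W$, which proves the claim.

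By the claim, every subset of a new set is new. A new set $T$ thus satisfies $2^{|T|}\le w$, that is, $|T|\le L$.
\end{proof}

\subsection{Repairing the Updates}

\begin{lemma}\label{lem:closure}
For every $D$ with $1\le D\le k$ there is a subspace $\Sh_D\subseteq\F^w$ such that
\begin{enumerate}
\item[(a)] $H_D=H_D(\Sh_D)$;
\item[(b)] $E_{D+L}(\Sh_D)=(\Sh_D)_\K$.
\end{enumerate}
In particular,
\begin{equation}\label{eq:key}
h_D\;\le\;h_{D+L}(\Sh_D)\;=\;\chi_{D+L}(\Sh_D).
\end{equation}
\end{lemma}

\begin{proof}
Choose a $\K$-basis $\sigma_1,\dots,\sigma_b$ of $H_D$. After clearing denominators, its entries lie in $\F[x][z]$. Put $\varphi_j:=\sigma_j(0)\in\F[x]^w$. Let $\Sh=\Sh_D$ be the $\F$-span of all coefficient vectors of the $\varphi_j$. Then $E_D\subseteq\Sh_\K=P_{[N]}$.

(a) For $a\in\F$, let $\tau_a$ be the automorphism of $\K$ that sends every $z_t$ to $z_t+a$ and fixes $\F$ and all $\xi^{(t)}$. It fixes every $C^{(t)}$ and maps $\Sh_\K$ onto itself.

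Take $\sigma\in H_D$, and obtain $\sigma'$ by applying $\tau_a$ to its coefficients. Applying $\tau_a$ to the constraints gives $C^{(t)}\sigma'(z_t+a)=0$. So the polynomial $\sigma'(z+a)$ belongs to $H_D$, and its value at zero, $\sigma'(a)$, lies in $\Sh_\K$. Since $\sigma'(a)=\tau_a(\sigma(a))$, we get $\sigma(a)\in\Sh_\K$.

This holds for all $a\in\F$, and $|\F|\ge D>\deg\sigma$. By interpolation, all coefficients of $\sigma$ lie in $\Sh_\K$.

(b) Let $T\subseteq[N]$ with $|T|\le L$. Write $\sigma_j=\sum_\mu\mu\,\sigma_{j,\mu}$, where $\mu$ ranges over the monomials in the blocks $x_t$ with $t\in T$, and $\sigma_{j,\mu}$ does not involve these blocks. The vectors $\sigma_{j,\mu}(0)$ are the $T$-coefficients of $\varphi_j$. By (a) and Observation~\ref{obs:coeff}, the coefficients of $\sigma_{j,\mu}$ lie in $\Sh_\K$.

For $t\notin T$, neither $C^{(t)}$ nor $z_t$ involves the blocks of $T$. Comparing coefficients of $\mu$ in the identity $C^{(t)}\sigma_j(z_t)=0$ therefore gives $C^{(t)}\sigma_{j,\mu}(z_t)=0$. So $\sigma_{j,\mu}$ can violate only the constraints in $T$, and
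\[
\sigma_{j,\mu}(z)\prod_{t\in T}(z-z_t)\ \in\ H_{D+L}(\Sh).
\]
The value of this polynomial at zero is a non-zero multiple of $\sigma_{j,\mu}(0)$. Hence $P_T\subseteq E_{D+L}(\Sh)$. By Lemma~\ref{lem:conc}, these spaces $P_T$ span $P_{[N]}=\Sh_\K$, which proves (b).

Finally, the inequality in~\eqref{eq:key} follows from (a), and the equality follows from (b) and Lemma~\ref{lem:count}(iii).
\end{proof}

\subsection{The Nullity and the Smallest Maximizer}

\begin{theorem}\label{thm:union}
For every subspace system and every scale $s\ge1$,
\[
s\,\delta^*\;\le\;h_k\;\le\;s\,\delta^*+Lw .
\]
If $s>(2L+1)w$, then for $D_1:=k-L-1$ we also have $H_{D_1}=H_{D_1}(S^*)$ and $E_{D_1}=S^*_\K$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:count}(i) and~\eqref{eq:chi}, $h_k\ge h_k(S^*)\ge s\delta^*$. By~\eqref{eq:key} and~\eqref{eq:chi},
\[
h_k\le s\,\delta(\Sh_k)+L\dim\Sh_k\le s\delta^*+Lw .
\]

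Now let $s>(2L+1)w$, and put $D_0:=D_1-L=k-2L-1\ge1$. We show that $\Sh_{D_1}\subseteq S^*\subseteq\Sh_{D_0}$.

\paragraph{Upper inclusion.}
Write $X=\Sh_{D_1}$ and $Y=X\cap S^*$. Since $D_1+L=k-1$, equation~\eqref{eq:key} and Lemma~\ref{lem:count}(i) give
\[
\chi_{k-1}(X)=h_{k-1}(X)\ge h_{k-1}(Y)\ge\chi_{k-1}(Y).
\]
By~\eqref{eq:chi}, this says that $s(\delta(X)-\delta(Y))\ge\dim X-\dim Y$. On the other hand, Lemma~\ref{lem:super} gives
\[
\delta(X)-\delta(Y)\le\delta(X+S^*)-\delta(S^*)\le0 .
\]
So $X=Y$, that is, $\Sh_{D_1}\subseteq S^*$.

\paragraph{Lower inclusion.}
By~\eqref{eq:chi}, Lemma~\ref{lem:count}(i) and~\eqref{eq:key},
\[
s\delta^*-(2L+1)w\;\le\;\chi_{D_0}(S^*)\;\le\;h_{D_0}\;\le\;\chi_{D_1}(\Sh_{D_0})\;\le\;s\,\delta(\Sh_{D_0}).
\]
Hence $\delta(\Sh_{D_0})>\delta^*-1$. As $\delta$ is integer-valued, $\Sh_{D_0}$ is a maximizer, and so it contains $S^*$.

\paragraph{Conclusion.}
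The upper inclusion and Lemma~\ref{lem:closure}(a) give $H_{D_1}=H_{D_1}(S^*)$, and thus $E_{D_1}\subseteq S^*_\K$. The lower inclusion and Lemma~\ref{lem:closure}(b), applied at $D_0$, give $S^*_\K\subseteq(\Sh_{D_0})_\K\subseteq E_{D_1}$.
\end{proof}

\section{The Algorithm}\label{sec:alg}

We now replace the indeterminates by random field elements. Let $R:=s\sum_ip_ir_i$ be the number of rows of the union matrix.

\begin{theorem}\label{thm:alg}
Given a subspace system and a scale $s\ge1$, there is a randomized algorithm that evaluates $C^{(1)},\dots,C^{(N)}$ at random points, performs $\Ot(w^{\omega-1}(R+w))$ further operations, and returns an integer $h$ and a subspace $S$. It has the following guarantees.
\begin{enumerate}
\item[(i)] Always, $h\ge s\delta^*$.
\item[(ii)] With probability at least $1-1/w$, we have $h\le s\delta^*+Lw$, and if $s>(2L+1)w$ then also $S=S^*$.
\end{enumerate}
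\end{theorem}

\begin{proof}
Assume first that $\F$ has a subset $\Omega$ of size $w(3wk^2+N^2)$.

\paragraph{Procedure.}
Draw every coordinate of $x$ independently and uniformly from $\Omega$. We mark the specialized objects with a bar. Use Lemma~\ref{lem:interp} to compute a reduced basis $b_1,\dots,b_w$ of
\[
\{\sigma\in\F[z]^w:\ \bar C^{(t)}\sigma(\bar z_t)=0\text{ for all }t\}.
\]
Since the basis is reduced, the polynomials $z^ib_j$ with $i+\deg b_j<D$ form a basis of $\bar H_D=\ker\bar\M_D$. Return
\[
h:=\sum_j\max(0,\,k-\deg b_j)=\dim\bar H_k,
\qquad
S:=\operatorname{span}\{b_j(0):\deg b_j<k-L-1\}.
\]
The running time is that of Lemma~\ref{lem:interp}.

\paragraph{Correctness.}
Specialization cannot increase the rank of a matrix. So $h\ge h_k\ge s\delta^*$, which is (i).

Let $D_1=k-L-1$. For each positive $D\in\{k,D_1,D_1-1\}$, fix a non-zero minor of $\M_D$ of maximum order. Its order is at most $wk$ and its entries have degree at most $k$, so it has degree at most $wk^2$. Multiply these minors by $\prod_tz_t\prod_{t<t'}(z_t-z_{t'})$, which has degree at most $N^2$. By Lemma~\ref{lem:SZ}, the product is non-zero at $\bar x$ with probability at least $1-1/w$. Assume that it is.

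Then $\dim\bar H_D=h_D$ for these values of $D$. In particular $h=h_k\le s\delta^*+Lw$ by Theorem~\ref{thm:union}.

Now suppose that $s>(2L+1)w$. Append to $\M_{D_1}$ the constant rows stating that every coefficient of $\sigma$ lies in $S^*$. By Theorem~\ref{thm:union} this does not increase the rank over $\K$. After specialization the extended matrix has at most that rank, and $\bar\M_{D_1}$ already attains it. So every member of $\bar H_{D_1}$ has its coefficients in $S^*$.

The subspace $S$ equals $\{\sigma(0):\sigma\in\bar H_{D_1}\}$, so $S\subseteq S^*$. Every $\bar z_t$ is non-zero, so the proof of Lemma~\ref{lem:count}(ii) applies after specialization and gives
\[
\dim S=h_{D_1}-h_{D_1-1}=\dim E_{D_1}=\dim S^* .
\]
Thus $S=S^*$.

\paragraph{Small fields.}
If $\F$ is too small, run the procedure over a finite extension $\F'$ of logarithmic degree. This costs a polylogarithmic factor. The matrices $C_i$ have coefficients in $\F$, so the Galois group of $\F'/\F$ preserves $\delta$. It therefore fixes the smallest maximizer over $\F'$, whose reduced echelon basis then has entries in $\F$. Hence $\delta^*$ and $S^*$ are the same over both fields.
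\end{proof}

\section{Shrunk Subspaces and Brascamp--Lieb Data}\label{sec:apps}

\subsection{Non-Commutative Rank}

Fix positive integers $\alpha$ and $\beta$, and define
\[
\operatorname{def}(U):=\alpha\dim U-\beta\dim\A U\qquad(U\subseteq\F^n).
\]
For $\alpha=\beta=1$, the maximum of this function is $n-\ncrank(\A)$ by~\eqref{eq:FR}.

Write $B(\xi)=\sum_i\xi_iA_i$. Consider the subspace system on $\F^w=\F^n\oplus\F^n$ with a single matrix,
\[
C(\xi):=\bigl(-B(\xi)\ \big|\ I_n\bigr),\qquad p_1:=\alpha+\beta,\qquad q:=\alpha .
\]

\begin{lemma}\label{lem:nc}
For this system, $\delta^*=\max_U\operatorname{def}(U)$ and $S^*=U^*\oplus\A U^*$, where $U^*$ is the smallest maximizer of $\operatorname{def}$.
\end{lemma}

\begin{proof}
If $\A U\subseteq W$, then $C(\xi)$ maps $(U\oplus W)_{\F(\xi)}$ onto $W_{\F(\xi)}$. Hence
\begin{equation}\label{eq:pair}
\delta(U\oplus W)=\alpha(\dim U+\dim W)-(\alpha+\beta)\dim W=\alpha\dim U-\beta\dim W .
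\end{equation}

We show that $S^*$ has this form. By the last paragraph of the proof of Theorem~\ref{thm:alg}, we may assume $|\F|>2$. For $b\in\F^m$ and $\lambda\in\F\setminus\{0\}$, consider the invertible linear map
\[
g(u,v):=(u,\ \lambda v+B(b)u).
\]
It satisfies $C(\xi)\,g=\lambda\,C((\xi-b)/\lambda)$. The substitution $\xi\mapsto(\xi-b)/\lambda$ is an automorphism of $\F(\xi)$ that fixes $\F$. So $\rho_1(gS)=\rho_1(S)$, and therefore $\delta(gS)=\delta(S)$, for every subspace $S\subseteq\F^w$. The smallest maximizer is unique, so $gS^*=S^*$.

Taking $b=0$ and $\lambda\ne1$ shows that $S^*=U^*\oplus W$ for some subspaces $U^*$ and $W$. Taking $\lambda=1$ and $b$ arbitrary shows that $\A U^*\subseteq W$. By~\eqref{eq:pair} and optimality, $W=\A U^*$, and so $\delta^*=\operatorname{def}(U^*)$.

For every $U$, equation~\eqref{eq:pair} gives $\operatorname{def}(U)=\delta(U\oplus\A U)\le\delta^*$. If equality holds, then $U\oplus\A U\supseteq S^*$, and so $U\supseteq U^*$.
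\end{proof}

\begin{theorem}\label{thm:ncrank}
Given $A_1,\dots,A_m\in\F^{n\times n}$ and positive integers $\alpha,\beta$, a maximizer of $\alpha\dim U-\beta\dim\A U$ can be computed by a Las Vegas algorithm in an expected $\Ot((\alpha+\beta)(m+n)n^\omega)$ operations.

In particular, $\ncrank(\A)$ and an optimal shrunk subspace can be computed in an expected $\Ot((m+n)n^\omega)$ operations. A Monte Carlo algorithm finds both in $\Ot(n\cdot\nnz+n^{\omega+1})$ operations, with probability at least $1-1/(2n)$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:alg} to the system above, with $w=2n$ and $s=(2L+1)w+1$. Then $N=O((\alpha+\beta)n\log n)$ and $R=nN$.

\paragraph{Cost.}
Evaluating the $N$ copies of $C$ means forming $N$ random linear combinations of $A_1,\dots,A_m$. This can be done directly in $O(N(\nnz+n^2))$ operations. It is also the product of an $N\times m$ matrix and an $m\times n^2$ matrix. Splitting both into $n\times n$ blocks gives the bound $\Ot((\alpha+\beta)(m+n)n^\omega)$. The remaining work is $\Ot(w^{\omega-1}R)=\Ot((\alpha+\beta)n^{\omega+1})$.

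With probability at least $1-1/w$ the returned subspace is $U^*\oplus\A U^*$, by Lemma~\ref{lem:nc}. This proves the Monte Carlo bound.

\paragraph{Verification.}
Let $U$ be the projection of the returned subspace onto the first summand. Compute $\A U$ and $e:=\operatorname{def}(U)$ deterministically in $O(mn^\omega)$ operations. Accept if $h<s(e+1)$, and repeat otherwise.

If we accept, then $s\delta^*\le h<s(e+1)$ by Theorem~\ref{thm:alg}(i). So $\delta^*\le e$, and $U$ is a maximizer. With probability at least $1-1/w\ge1/2$ we have $U=U^*$ and $h\le s\delta^*+Lw<s(\delta^*+1)$, and then we do accept.
\end{proof}

\begin{corollary}\label{cor:approx}
For $0<\varepsilon\le1$, in $\Ot((\nnz+n^\omega)/\varepsilon)$ operations one can compute a number $r$ with $r\le\ncrank(\A)$, such that $r\ge\ncrank(\A)-\varepsilon n$ with probability at least $1-1/(2n)$.
\end{corollary}

\begin{proof}
Take $\alpha=\beta=1$ and $s=\lceil2L/\varepsilon\rceil$ in Theorem~\ref{thm:alg}, and return $r:=n-h/s$. The error is at most $Lw/s\le\varepsilon n$. Here $N=2s$ and $R=2sn$, which gives the running time.
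\end{proof}

\begin{remark}[Comparison with the usual blow-up]\label{rem:loewner}
Let $\alpha=\beta=1$, so that $k=s$ and $N=2s$, and write $B_t=B(\xi^{(t)})$. Put $\pi(z)=\prod_{j>s}(z-z_j)$. The pairs $(f,g)$ of degree less than $s$ that satisfy the last $s$ constraints are
\[
f=\sum_{j>s}\frac{\pi(z)}{z-z_j}\,v_j,
\qquad
g=\sum_{j>s}\frac{\pi(z)}{z-z_j}\,B_jv_j,
\]
for arbitrary vectors $v_j$. Imposing the first $s$ constraints shows that $h_k$ is the nullity of the block Loewner matrix
\[
\left(\frac{B_i-B_j}{z_i-z_j}\right)_{i\le s<j}.
\]
This is a blow-up of $\A$ of order $s$ that is built from only $2s$ members of $\A$. By Theorem~\ref{thm:union}, its rank is at least $s\cdot\ncrank(\A)-2n\log_2(2n)$.
\end{remark}

\subsection{Brascamp--Lieb Finiteness}

A Brascamp--Lieb datum consists of surjective linear maps $C_i:\mathbb{R}^n\to\mathbb{R}^{r_i}$ and exponents $p_i/q$, for $1\le i\le\ell$. Here $p_i$ and $q$ are positive integers. Bennett, Carbery, Christ and Tao~\cite{BCCT08} proved that its constant is finite if and only if
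\[
\sum_ip_ir_i=qn
\qquad\text{and}\qquad
q\dim S\le\sum_ip_i\dim C_i(S)\ \text{ for every subspace }S\subseteq\mathbb{R}^n .
\]
The reduction in~\cite{GGOW18} turns this into a non-commutative rank problem of size $qn$. Our framework applies to it directly.

\begin{theorem}\label{thm:BL}
Finiteness of the Brascamp--Lieb constant can be decided by a Las Vegas algorithm in an expected $\Ot(qn^{\omega+1})$ arithmetic operations. If the subspace condition is the one that fails, the algorithm returns a subspace that violates it most.
\end{theorem}

\begin{proof}
We may assume $n\ge2$. First check that $\sum_ip_ir_i=qn$. The datum is then a subspace system with constant matrices and $w=n$, and the subspace condition says that $\delta^*=0$.

Apply Theorem~\ref{thm:alg} with $s=(2L+1)n+1$. There are $R=sqn$ rows, so the cost is $\Ot(qn^{\omega+1})$. For the returned subspace $S$, compute $e:=\delta(S)$ directly. There are at most $qn$ maps, so this takes $O(qn^{\omega+1})$ operations. Accept if $h<s(e+1)$. As in Theorem~\ref{thm:ncrank}, acceptance certifies that $e=\delta^*$, and it occurs with probability at least $1/2$.
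\end{proof}

\end{document}
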